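# Random diagrams and irreducible admissible representations of GL₂(F) of large Gelfand–Kirillov dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p>2$ and let $F\ne\mathbb Q_p$ be a finite extension of $\mathbb Q_p$. We construct irreducible admissible mod $p$ representations of $\mathrm{GL}_2(F)$ of Gelfand–Kirillov dimension greater than $[F:\mathbb Q_p]$. We deduce that the Dospinescu–Schraen conjecture on infinitesimal characters fails for $\mathrm{GL}_2(F)$, even for unitary representations. On the way we show that every nonzero two-sided ideal in the mod $p$ Iwasawa algebra of a uniform group with simple Lie algebra has finite codimension.

## 1. Introduction

Let $F/\mathbb Q_p$ have degree $d$ and ring of integers $\mathcal O$. The Gelfand–Kirillov dimension $\delta(\pi)$ of an admissible smooth mod $p$ representation of $\mathrm{GL}_n(F)$ is the integer for which the invariants under $1+p^mM_n(\mathcal O)$ have dimension $\asymp p^{m\delta(\pi)}$. We consider two problems.

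1. If $\pi$ is irreducible and admissible, is $\delta(\pi)$ at most $d\binom n2$, the dimension of the flag variety? This bound holds for complex representations.
2. Do the locally $\mathbb Q_p$-analytic vectors of an absolutely irreducible admissible Banach representation have an infinitesimal character? This was conjectured by Dospinescu and Schraen [DS].

**Previous results.** For $\mathrm{GL}_2(F)$, the equality $\delta=d$ is known for principal series, for many representations in the cohomology of Shimura curves [BHHMS, DL], and for infinite-dimensional representations satisfying a Casimir condition [Zh]. To my knowledge, no irreducible admissible example with $\delta>d$ was known.

Problem 2 has a positive answer for unitary representations of $\mathrm{GL}_2(\mathbb Q_p)$ [Do]. Fu [Fu] found a counterexample for the units of the quaternion division algebra over $\mathbb Q_p$. His method needs compactness modulo the centre, and he asked whether the conjecture holds for quasi-split groups. We shall use the following result.

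**Sorgdrager's theorem [So].** *Let $p>2$. An admissible Banach representation of $\mathrm{GL}_2(F)$ whose locally analytic vectors have an infinitesimal character has Gelfand–Kirillov dimension at most $d$.*

Here the dimension of a Banach representation equals that of the reduction of an invariant unit ball.

**New results.** Both problems have a negative answer.

**Theorem A.** *Let $p>2$ and $F\ne\mathbb Q_p$. There is an absolutely irreducible admissible supersingular representation $\pi$ of $\mathrm{GL}_2(F)$ over a finite field with $\delta(\pi)>d$. For every $n\ge2$, there is an irreducible admissible representation of $\mathrm{GL}_n(F)$ over $\overline{\mathbb F}_p$ with $\delta\ge d\binom n2+\lfloor n/2\rfloor$.*

**Theorem B.** *Let $p>2$ and $F\ne\mathbb Q_p$. There is an absolutely irreducible admissible unitary Banach representation of $\mathrm{GL}_2(F)$, over a finite extension of $\mathbb Q_p$, whose locally analytic vectors have no infinitesimal character.*

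Theorem 6.1 shows more: in the diagram construction of [Pa1, BP], dimension greater than $d$ occurs with probability one. The proof needs the following theorem, valid for all $p$.

**Theorem C.** *Let $k$ be a finite field of characteristic $p$, and let $H$ be a uniform pro-$p$ group whose Lie algebra is simple over $\mathbb Q_p$. Every nonzero two-sided ideal of $k[[H]]$ has finite codimension.*

This answers the question of Ardakov and Brown on prime ideals [AB, Question G] for these algebras. Earlier results include the case $\mathfrak{sl}_2(\mathbb Q_p)$ [AWZ] and lower bounds on heights of ideals [AW].

**Method.** Le [Le] fixes the action of $\mathrm{GL}_2(\mathcal O)$ on an injective module and twists the action of $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$ by infinitely many independent parameters, which destroy subrepresentations. His parameters sit on infinitely many direct summands, so his representations are not admissible. We put the parameters in the infinitely many socle layers of one admissible injective module, and choose them at random. A counting argument then shows that no small supersingular subrepresentation survives. The outcome resembles the generic non-holonomic $D$-modules of Bernstein and Lunts [BeL].

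The examples are not explicit, and we do not determine their exact dimension.

## 2. Standard facts

Throughout, $k$ is a finite field of characteristic $p$, and $\dim$ means $k$-dimension. Let $H$ be a uniform group of dimension $D$. Put $\Lambda=k[[H]]$, with maximal ideal $\mathfrak m$. Duality $\pi\mapsto\pi^\vee$ identifies admissible representations of $H$ with finitely generated $\Lambda$-modules. We write $\pi[\mathfrak m^n]$ for the vectors killed by $\mathfrak m^n$.

We use the following facts about finitely generated modules $M$.

**(F1)** [DDMS, AB, EP] The ring $\Lambda$ is a noetherian domain, and $S=\operatorname{gr}\Lambda=\operatorname{Sym}(k\otimes H/H^p)$. The Artin–Rees lemma holds for $\mathfrak m$. The support $\operatorname{Ch}(M)$ of $\operatorname{gr}M$ is independent of the good filtration and is additive in exact sequences. Its dimension $\delta(M)$ is unchanged on passing to an open uniform subgroup, and $\delta(\pi^\vee)$ is the Gelfand–Kirillov dimension of $\pi$.

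The function $\dim M/\mathfrak m^nM$ is eventually a polynomial of degree $\delta(M)$. The multiplicity
$$\mu_j(M)=\lim_n j!\,n^{-j}\dim M/\mathfrak m^nM$$
is an integer, additive on modules with $\delta\le j$. The module $M$ is torsion if and only if $\delta(M)<D$.

**(F2)** [Bj; LvO, Ch. III] Call $M$ *pure* if all its nonzero submodules have dimension $\delta(M)$. A pure module has a good filtration for which all associated primes of $\operatorname{gr}M$ have dimension $\delta(M)$.

**(F3)** [AVV] For a multiplicative set $\Sigma$ of nonzero homogeneous elements of $S$, there is an exact microlocalization functor $M\mapsto M_\Sigma=\Lambda_\Sigma\otimes_\Lambda M$. A good filtration on $M$ induces a complete separated filtration on $M_\Sigma$, with $\operatorname{gr}M_\Sigma=\Sigma^{-1}\operatorname{gr}M$. For $\Sigma\subset\Sigma'$ there are natural filtered maps $M\to M_\Sigma\to M_{\Sigma'}$.

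## 3. Proof of Theorem C

Controlling subgroups, Goldie rank, conjugation by $p$-power elements and Moore determinants are all used in Ardakov's work on nilpotent groups [Ar]. The additional point here is to microlocalize with respect to the lattice chosen in Step 3.

Call $(\Gamma,P)$ *bad* if $\Gamma\subset H$ is an open subgroup and $P$ is a nonzero prime ideal of $k[[\Gamma]]$ of infinite codimension. Every proper ideal contains a product of primes containing it. So if the theorem fails, a bad pair exists. Choose one for which $A=k[[\Gamma]]/P$ has minimal Goldie rank.

**Step 1. If $U\subset\Gamma$ is open and normal, then $(U,P\cap k[[U]])$ is again a minimal bad pair.**

For $0\ne x\in P$, the module $k[[\Gamma]]x$ has full rank over the Ore domain $k[[U]]$. Hence $P\cap k[[U]]\neq0$. This ideal has infinite codimension, because $A$ is finite over $k[[U]]$. It is the intersection of the $\Gamma$-conjugates of a prime $P_1$ [Pas, §14], so $(U,P_1)$ is bad.

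The Goldie rank of a semiprime noetherian ring is the maximal length of a chain of right annihilators. It therefore cannot increase on passing to a semiprime noetherian subring. It is also the sum of the ranks of the quotients by the minimal primes. Minimality now forces $P\cap k[[U]]=P_1$, with the same Goldie rank.

**Step 2. We may assume that only constant functions preserve $P$.**

A locally constant function $c:\Gamma\to k$ acts on measures $x\in k[[\Gamma]]$ by multiplication, written $c\cdot x$. The functions with $c\cdot P\subset P$ form a subalgebra stable under left and right translation. It therefore equals $C^\infty(\Gamma/\Gamma_1,k)$ for a closed normal subgroup $\Gamma_1$. Since the Lie algebra is simple and $\Gamma$ is torsion-free, $\Gamma_1$ is trivial or open.

Suppose it is trivial. Choose $x\in P$ and a compact open set $Y$ with $x(Y)\neq0$. Then $1_Y\cdot x\in P$ has nonzero augmentation and is a unit, which is absurd.

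So $\Gamma_1$ is open, and $P=\bigoplus_g(P\cap k[[\Gamma_1]])g$, with $g$ running over coset representatives. If a function on $\Gamma_1$ preserves $P\cap k[[\Gamma_1]]$, its extension by zero preserves $P$, so the function is constant. By Step 1 we may replace $\Gamma$ by $\Gamma_1$.

**Step 3. The lattice.**

Choose a $\Gamma$-stable lattice $\mathfrak l_0$ in the Lie algebra, and put
$$\mathfrak l=\sum_{h\in\Gamma}(1-\operatorname{Ad}h)\,\mathfrak l_0 .$$
This spans a nonzero ideal, so it is a lattice. After scaling $\mathfrak l_0$, we may assume that $U=\exp\mathfrak l$ is an open normal uniform subgroup of $\Gamma$. For the rest of this proof, $\mathfrak m$, $S$ and $\operatorname{Ch}$ refer to $U$.

View $A$ as a left $k[[U]]$-module with its $\mathfrak m$-adic filtration. Since $\dim A=\infty$, there is a minimal prime $\mathfrak p$ of $\operatorname{Ch}(A)$ other than the irrelevant ideal. Choose a basis $Y_1,\dots,Y_D$ of $\mathfrak l$ such that the reductions $\bar Y_{a+1},\dots,\bar Y_D$ form a basis of $\mathfrak p\cap(\mathfrak l/p\mathfrak l)$. Then $a\geq1$. Put $b_i=\exp(Y_i)-1$.

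Fix $X\in\mathfrak l_0$. Define $c_i:\Gamma\to\mathbb F_p$ by
$$X-\operatorname{Ad}(h)X\equiv\sum_i c_i(h)Y_i \pmod{p\mathfrak l}.$$
Put $g_s=\exp(p^sX)$. For large $s$, uniformly in $h$, the Campbell–Hausdorff formula gives
$$g_shg_s^{-1}h^{-1}\equiv\prod_i\exp(p^sY_i)^{c_i(h)}\pmod{U^{p^{s+1}}}.$$
This element is congruent to $1+\sum_i c_i(h)b_i^{p^s}$ modulo $\mathfrak m^{2p^s}$. By linearity and continuity, every $x\in k[[\Gamma]]$ satisfies
$$g_sxg_s^{-1}-x\equiv\sum_i b_i^{p^s}(c_i\cdot x)\pmod{\mathfrak m^{2p^s}k[[\Gamma]]}.$$
Take $x\in P$, and let $y_i\in A$ be the image of $c_i\cdot x$. Then
$$\sum_i b_i^{p^s}y_i\in\mathfrak m^{2p^s}A\qquad(s\gg0).\tag{1}$$

Let $\Sigma$ be the set of homogeneous elements of $S$ outside $\mathfrak p$.

**Step 4. The elements $y_1,\dots,y_a$ vanish in $A_\Sigma$.**

Let $\nu$ denote filtration degree in $A_\Sigma$. Some power $\mathfrak p^t$ kills $\operatorname{gr}A_\Sigma$. Hence
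$$\nu(b_i^{p^s}y_i)\ge p^s+\lfloor p^s/t\rfloor\qquad(i>a).$$
Suppose that $\nu_0=\min_{i\le a}\nu(y_i)$ is finite, and let $\bar y_i$ be the class of $y_i$ in degree $\nu_0$. Then (1) gives
$$\sum_{i\le a}\bar Y_i^{p^s}\bar y_i=0\qquad(s\gg0).$$
Take $a$ consecutive values of $s$. The determinant of the resulting system is a Moore determinant, hence a product of nontrivial $\mathbb F_p$-linear combinations of $\bar Y_1,\dots,\bar Y_a$. It lies in $\Sigma$, so all $\bar y_i$ vanish. This contradicts the choice of $\nu_0$.

**Step 5. The map $A\to A_\Sigma$ is injective.**

Its kernel $T$ is a left $k[[U]]$-submodule and, by functoriality, a right ideal. By exactness, $T_\Sigma=0$.

Suppose $T\ne0$. Let $J$ be its left annihilator in the prime ring $B=k[[U]]/(P\cap k[[U]])$. The intersection of the finitely many $\Gamma$-conjugates of $J$ kills the nonzero two-sided ideal $\sum_h hT$ of the prime ring $A$. This intersection is therefore zero, and so $J=0$.

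Finitely many generators of the right ideal $T$ now give an embedding $B\hookrightarrow T^j$ of left modules. Hence $\operatorname{Ch}(T)\supset\operatorname{Ch}(B)\supset\operatorname{Ch}(A)\ni\mathfrak p$. This contradicts $T_\Sigma=0$.

**Conclusion.** Steps 4 and 5 give $c_1\cdot P\subset P$. By Step 2, $c_1$ is constant, so $c_1=c_1(1)=0$. This holds for every $X\in\mathfrak l_0$, contradicting the definition of $\mathfrak l$. ∎

## 4. Dimensions of spaces of homomorphisms

From now on $p>2$ and $d\ge2$. Let $\varpi$ be a uniformizer, $q$ the size of the residue field, and $e$ the ramification index, so that $q^e=p^d$. Put
$$G=\mathrm{GL}_2(F)/\varpi^{\mathbb Z}(1+\varpi\mathcal O).$$
Its centre is $Z\cong\mathbb F_q^\times$. Let $K,I,I_1$ be the images of $\mathrm{GL}_2(\mathcal O)$, the upper Iwahori subgroup, and its pro-$p$ Sylow subgroup. Let $N=\langle I,\Pi\rangle$. Then
$$[K:I]=q+1,\qquad [N:I]=2,\qquad G=K*_IN.$$

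Let $H$ be the image of $1+p^2M_2(\mathcal O)$. It is uniform of dimension $D=3d$. Its Lie algebra $\mathfrak{sl}_2(F)$ is simple over $\mathbb Q_p$, so Theorem C applies.

For a finite-dimensional smooth $H$-representation $X$, let $g(X)=\dim X_H=\dim(X^\vee)^H$ be its minimal number of generators. Let $\sigma(X)$ be the dimension of the socle of the $\mathfrak m$-adic graded module $\operatorname{gr}X^\vee$. Taking symbols shows that $g(X)\le\sigma(X)$.

**Lemma 4.1.** *For subrepresentations $X$ of a fixed admissible $\Omega$, we have $\sigma(X)=o(\dim X)$ as $\dim X\to\infty$.*

*Proof.* Let $Y$ be a finite-dimensional graded $S$-module and $x$ a variable. Counting Jordan blocks gives $\dim(\ker x\cap x^\ell Y)\le\dim Y/\ell$. Thus
$$\dim\operatorname{soc}Y\le\dim Y/\ell+\dim\operatorname{soc}(Y/x^\ell Y).$$
Applying this to each variable in turn gives $\sigma(X)\le D\dim X/\ell+\ell^D\dim\Omega^H$ for every $\ell$. ∎

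The next proof adapts Stafford's argument for simple noetherian rings [St].

**Lemma 4.2.** *Let $\tau$ be an admissible $H$-representation with torsion dual, and let $j\geq1$. There is an $H$-map $\theta:\tau^j\to C^\infty(H,k)^D$ with finite-dimensional kernel. Consequently, for all finite-dimensional $X$,*
$$j\dim\operatorname{Hom}_H(X,\tau)\le D\dim X+g(X)\dim\ker\theta.\tag{2}$$

*Proof.* We claim that a finitely generated torsion module $M$ with $\delta(M)\le i$, where $i\ge1$, contains an element $z$ with $\delta(M/\Lambda z)<i$.

Induct on $\mu_i(M)$. We may divide by the largest submodule of dimension less than $i$, and assume $M\ne0$. Choose a nonzero submodule $M'$ with $\mu_i(M')$ minimal. Every proper quotient of $M'$ has dimension less than $i$. By induction there is $z$ with $\delta(M/(\Lambda z+M'))<i$.

Choose $x\neq0$ with $xz=0$. By Theorem C the infinite-dimensional module $M'$ is faithful, so $xz'\ne0$ for some $z'\in M'$. Then $\Lambda(z+z')$ meets $M'$ nontrivially, and $\Lambda(z+z')+M'=\Lambda z+M'$. So $z+z'$ proves the claim.

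Applying the claim at most $D$ times gives a map $\Lambda^D\to(\tau^j)^\vee$ with finite cokernel. Its dual is $\theta$. Inequality (2) follows by applying $\operatorname{Hom}_H(X,-)$. ∎

Fix a character $\zeta:Z\to k^\times$. Let $C$ be one of $K,I,N$, and choose a uniform $H'\subset H$ that is open and normal in $C$. For an admissible $C$-representation $\tau$ on which $Z$ acts by $\zeta$, put
$$r_C(\tau)=\frac{\operatorname{rank}_{k[[H']]}\tau^\vee}{[C:H'Z]}.$$
This is independent of $H'$.

**Lemma 4.3.** *For every $\varepsilon>0$ there is a constant $c$ such that*
$$\bigl|\dim\operatorname{Hom}_C(X,\tau)-r_C(\tau)\dim X\bigr|\le\varepsilon\dim X+c\,g(X)$$
*for every finite-dimensional smooth $C$-representation $X$ on which $Z$ acts by $\zeta$.*

*Proof.* Let $\Lambda'=k[[H']]$, with skew field of fractions $\mathcal D$. The quotient $R$ of $k[[C]]$ in which $Z$ acts by $\zeta^{-1}$ is a crossed product $\Lambda'*(C/H'Z)$. We first show that its localization $\mathcal Q=\mathcal D*(C/H'Z)$ is simple. It suffices to show that the action on $\mathcal D$ is outer.

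Suppose $\gamma\in C$ acts by $x\mapsto u^{-1}xu$, with $u\in\mathcal D^\times$. Then $\{x\in\Lambda':xu\in\Lambda'\}$ is a nonzero two-sided ideal. By Theorem C, $(\Lambda'+\Lambda'u)/\Lambda'$ is finite. Since $\operatorname{Ext}^1_{\Lambda'}(k,\Lambda')=0$ and $\mathcal D$ is torsion-free, we get $u\in\Lambda'$. Likewise $u^{-1}\in\Lambda'$.

Thus $u\gamma$ is a measure on $H'\gamma$ with nonzero total mass, invariant under conjugation by $H'$. The pro-$p$ group $H'$ therefore has a fixed point in each finite quotient of $H'\gamma$, and hence in $H'\gamma$. The centralizer of $H'$ in $G$ is $Z$, so $\gamma\in H'Z$. This proves that $\mathcal Q$ is simple.

It follows that $(\tau^\vee)^a$ and $R^b$ become isomorphic over $\mathcal Q$, for some integers with $b/a=r_C(\tau)$. Clearing denominators gives $R$-maps in both directions with torsion cokernels. Apply $\operatorname{Hom}_R(-,X^\vee)$, and bound the contributions of the cokernels by (2) for $H'$, with $j$ large. Since $\dim X_{H'}\le[H:H']g(X)$, both inequalities follow. ∎

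## 5. Small supersingular representations have large overlaps

Put $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $t=w\Pi=\operatorname{diag}(\varpi,1)$. Let $U_0=\left(\begin{smallmatrix}1&\mathcal O\\0&1\end{smallmatrix}\right)$, and let $u$ run over representatives of $U_0/tU_0t^{-1}$. The Hecke operator $\mathsf U=\sum_u ut$ preserves $I_1$-invariants.

Call an irreducible admissible representation $\pi$ *supersingular* if it is infinite-dimensional and $\mathsf U$ is nilpotent on $\pi^{I_1}$. Over $\overline{\mathbb F}_p$ this is the notion of [BL].

Let $x_0$ be the vertex of the Bruhat–Tits tree fixed by $K$, and let $x_1=\Pi x_0$. For $x=\gamma x_0$, put $H_x=\gamma H\gamma^{-1}$, and let $\mathfrak m_x$ be the maximal ideal of $k[[H_x]]$. For an admissible $G$-representation $\Omega$ and $0\le s\le e$, put
$$E_{n,s}=\sum_{\operatorname{dist}(x,x_0)\le s}\Omega[\mathfrak m_x^n],\qquad E'_{n,s}=\sum_{\operatorname{dist}(x,x_1)\le s}\Omega[\mathfrak m_x^n].$$
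Then $E'_{n,s}=\Pi E_{n,s}$. All the groups $H_x$ that occur lie in $K$, so **both spaces depend only on $\Omega|_K$**.

**Proposition 5.1.** *Let $\pi\subset\Omega$ be supersingular with $\delta(\pi)\le d$. Put*
$$V_{n,s}=\pi\cap E_{n,s},\qquad W_{n,s}=V_{n,s}\cap E'_{n,s}=V_{n,s}\cap\Pi V_{n,s}.$$
*Then, for some $s\le e$,*
$$\limsup_{n\to\infty}\frac{(q+1)\dim W_{n,s}}{2\dim V_{n,s}}>1.$$

*Proof.* Suppose not, and put $M=\pi^\vee$.

**Step 1. Growth.** For $s<e$ we have $V_{n,s}+\Pi V_{n,s}\subset W_{n,s+1}$. Our assumption gives
$$\dim V_{n,s+1}\ge\Bigl(\tfrac{q+1}2\bigl(2-\tfrac2{q+1}\bigr)-o(1)\Bigr)\dim V_{n,s}=(q-o(1))\dim V_{n,s}.$$
Hence $\dim V_{n,e}\ge(p^d-o(1))\dim\pi[\mathfrak m^n]$.

If $\operatorname{dist}(x,x_0)\le e$, then $H^p\subset H_x$. Put $c_0=D(p-1)$. Every monomial of degree at least $pn+c_0$ in $S$ is divisible by a product of $n$ $p$-th powers of variables. Therefore
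$$\Omega[\mathfrak m_x^n]\subset\Omega[\mathfrak m^{pn+c_0}].\tag{3}$$
Comparing Hilbert polynomials, we obtain $\delta(M)=d$ and
$$\dim\bigl(\pi[\mathfrak m^{pn+c_0}]/V_{n,e}\bigr)=o(n^d).\tag{4}$$

The largest submodule of $M$ of dimension less than $d$ does not depend on the choice of open uniform subgroup. It is therefore $G$-stable, and so zero. Thus $M$ is pure.

**Step 2. The characteristic variety.** For $y\in\mathbb P^1(F)$, let $B_y$ be its stabilizer. Let $\mathcal Z_y\subset\operatorname{Spec}S$ be the $d$-dimensional linear space cut out by the image of $H\cap B_y$ in $H/H^p$. It depends only on $y$ modulo $p$. We claim that
$$\operatorname{Ch}(M)\subset\bigcup_y\mathcal Z_y.$$

Suppose some component of $\operatorname{Ch}(M)$, with prime ideal $\mathfrak p$, lies in no $\mathcal Z_y$. By (F2) it has dimension $d$. Let $n_0$ be the number of vertices $x$ with $\operatorname{dist}(x,x_0)\le e$. For each of them choose an end $y$ such that $x$ lies on the ray from $x_0$ to $y$. Then $H\cap B_y\subset H_x$. So we can choose $h_x\in H\cap H_x$ whose class $\theta_x\in S_1$ is not in $\mathfrak p$.

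Let $m$ be a large power of $p$. Put
$$n=n_0m,\qquad n'=pn+c_0,\qquad \Theta=\prod_x(h_x^m-1)\in\mathfrak m^n.$$
The commutators of the $h_x^m$ lie in $H^{m^2}$, and $m^2\ge n'$. So the factors of $\Theta$ commute on $\Omega[\mathfrak m^{n'}]$.

For $v\in\Omega[\mathfrak m_x^n]$, inclusion (3) gives
$$(h_x^m-1)v\in\Omega[\mathfrak m_x^{n-m}]\subset\Omega[\mathfrak m^{n'-pm}].$$
Applying the other factors gives $\Theta v\in\Omega[\mathfrak m^{n'-n-m}]$. By (4), the map
$$\Theta:\pi[\mathfrak m^{n'}]\longrightarrow\pi[\mathfrak m^{n'-n}]/\pi[\mathfrak m^{n'-n-m}]$$
has rank $o(n^d)$.

Put $\theta=\prod_x\theta_x$. The graded map of the dual is, up to sign, multiplication by $\theta^m$ on the pieces $\operatorname{gr}_iM$ with $n'-n-m\le i<n'-n$. Its rank is at least the total dimension, in these degrees, of $\operatorname{gr}M$ modulo $\theta$-power torsion. That quotient has Krull dimension $d$, because $\theta\notin\mathfrak p$. So the rank is at least a positive constant times $n^d$. This contradiction proves the claim.

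**Step 3. Splitting.** Let $\infty$ be the point fixed by the upper triangular matrices. Let $\mathcal Z^-$ be the union of the $\mathcal Z_y$ with $y\equiv\infty\pmod\varpi$, and let $\mathcal Z^+$ be the union of the others. Two Borel subalgebras that are distinct modulo $\varpi$ span $\mathfrak{sl}_2(\mathcal O)$. Hence $\mathcal Z^+\cap\mathcal Z^-=\{0\}$.

Let $M^\pm$ be the largest $\Lambda$-submodule of $M$ with characteristic variety in $\mathcal Z^\pm$. These submodules are $I$-stable. Purity gives $M^+\cap M^-=0$. Also
$$\gamma M^-\subset M^+\qquad(\gamma\in K\smallsetminus I).\tag{5}$$

We show that $M^+\oplus M^-$ has finite codimension in $M$. Let $(f_i)$ consist of homogeneous generators of the ideal of $\mathcal Z^-$, together with homogeneous generators of the ideal of $\mathcal Z^+$. Their only common zero is the origin. Using (F3), form the filtered module
$$\widetilde M=\ker\Bigl(\bigoplus_iM_{\langle f_i\rangle}\to\bigoplus_{i<j}M_{\langle f_i,f_j\rangle}\Bigr),$$
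where the map is the Čech differential and brackets denote generated multiplicative sets.

The terms with $f_i,f_j$ from different families vanish. So $\widetilde M=\widetilde M^+\oplus\widetilde M^-$, where $\operatorname{gr}\widetilde M^\pm$ is supported on $\mathcal Z^\pm$. Consider the maps
$$\operatorname{gr}M\to\operatorname{gr}\widetilde M\hookrightarrow\ker\Bigl(\bigoplus_i(\operatorname{gr}M)_{f_i}\to\bigoplus_{i<j}(\operatorname{gr}M)_{f_if_j}\Bigr).$$
By Serre's theorem on graded modules, the composite is an isomorphism in large degrees. By completeness, $\mathfrak m^nM\cong\operatorname{Fil}^n\widetilde M$ for large $n$. Thus $\mathfrak m^nM\subset M^+\oplus M^-$.

Put $\bar M=M/M^-$. It is nonzero by (5). It contains $M^+$ with finite codimension, and it has no nonzero finite submodule by maximality of $M^-$. So $\bar M$ is pure of dimension $d$, and $\operatorname{Ch}(\bar M)\subset\mathcal Z^+$.

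**Step 4. We have $\Pi M^+\subset M^-$.** Let $Y$ be a finitely generated $k[[I]]$-module with $\operatorname{Ch}(Y)\subset\mathcal Z^+$. Let $\mathfrak n$ be the maximal ideal of $k[[U_0\cap H]]$. The symbols coming from $U_0\cap H$ are coordinates on each $\mathcal Z_y\subset\mathcal Z^+$. Hence $\operatorname{gr}Y$ is finite over $\operatorname{gr}k[[U_0\cap H]]$, and for some $c$,
$$\mathfrak m^{n+c}Y\subset\mathfrak n^nY\subset\mathfrak m^nY.$$
It follows that $\mu_d(Y)=\operatorname{rank}_{k[[U_0\cap H]]}Y$.

Let $Y^\Pi$ be the twist of $Y$ by $\Pi$. Its $\mathfrak m$-adic filtration is the $\mathfrak m_{x_1}$-adic filtration of $Y$. Since $U_0\cap H$ has index $q$ in $U_0\cap H_{x_1}$,
$$\mu_d(Y^\Pi)\le\operatorname{rank}_{k[[U_0\cap H_{x_1}]]}Y=\mu_d(Y)/q.\tag{6}$$

Now let $Y$ be the image of $\Pi M^+$ in $\bar M$. Then $Y^\Pi$ is a quotient of $M^+$, so (6) applies to both $Y$ and $Y^\Pi$. Thus $\mu_d(Y)=0$, and purity of $\bar M$ gives $Y=0$.

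**Step 5. The contradiction.** As in work on presentations of supersingular representations [Sch], we use the regular local ring $A=k[[U_0]]$, of dimension $d$, and its finite flat endomorphism $\varphi$ induced by $t$. The module $\bar M$ is finite over $A$. By (F2) and the first paragraph of Step 4, it is torsion-free.

By (5) and Step 4, $t^{-1}M^-=\Pi wM^-\subset M^-$. So $\pi^+=(M^-)^\perp\subset\pi$ is nonzero and stable under $I$ and $t$. The sum map $\bigoplus_u ut\pi^+\to\pi^+$ is dual to an $A$-linear map
$$\psi:\bar M\longrightarrow\bigoplus_uM/utM^-\cong\varphi^*\bar M.$$
For distinct representatives $u,u'$ we have $wu'^{-1}uw\notin I$. Therefore (5) and Step 4 give
$$(u't)^{-1}ut\,M^+=\Pi(wu'^{-1}uw)\Pi M^+\subset M^-.$$
So $utM^+$ maps into the summand indexed by $u$, where its image has finite codimension. Hence $\psi$ has finite cokernel. Its source and target are torsion-free of the same rank, so $\psi$ is injective.

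Here we use $d\ge2$. The map $\psi$ is an isomorphism in codimension one, so it induces an isomorphism of reflexive hulls. The torsion module $T=\bar M^{**}/\bar M$ therefore surjects onto $\varphi^*T$. Its annihilator $\mathfrak a\ne0$ satisfies $\mathfrak a\subset\varphi(\mathfrak a)A$. Since $\bigcap_n\varphi^n(\mathfrak m_A)A=0$, this forces $\mathfrak a=A$. Thus $T=0$ and $\psi$ is an isomorphism.

We have shown that $\pi^+=\bigoplus_u ut\pi^+$. So $\mathsf U$ is injective on the nonzero space $(\pi^+)^{I_1}$, which it preserves. This contradicts supersingularity. ∎

## 6. Random twists

Fix a nonzero admissible $G$-representation $\Omega$ over $k$, with central character $\zeta$, such that $\Omega|_K$ is injective. Put $r=r_K(\Omega)>0$. Then
$$r_I(\Omega)=(q+1)r,\qquad r_N(\Omega)=\tfrac{q+1}2\,r.$$

Give the compact group $\mathcal B=\operatorname{Hom}_I(\Omega/\Omega^{I_1},\Omega)$ its Haar probability measure. Each $b\in\mathcal B$ is a locally nilpotent endomorphism of $\Omega$. Put
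$$\Pi_b=(1+b)^{-1}\Pi(1+b).$$
Since $G=K*_IN$, the given $K$-action and the operator $\Pi_b$ define an admissible $G$-representation $\Omega_b$. We have $\Pi_b=\Pi$ on $\Omega^{I_1}$.

**Theorem 6.1.** *For almost every $b$, every supersingular subrepresentation of $\Omega_b$ has Gelfand–Kirillov dimension greater than $d$.*

We bound the probability that a given subspace is $\Pi_b$-stable, and then count the subspaces that must be considered.

**Lemma 6.2.** *Uniformly over finite-dimensional $I$-stable $W\subset\Omega$, as $\dim W\to\infty$,*
$$\Pr(\Pi_bW=W)\le|\operatorname{End}_I(W)|\cdot|k|^{-(\frac{q+1}2r-o(1))\dim W}.$$

*Proof.* Since $\Omega|_I$ is injective, $b|_W$ is uniformly distributed in $\operatorname{Hom}_I(W/W^{I_1},\Omega)$. This space has bounded codimension in $\operatorname{Hom}_I(W,\Omega)$. By Lemmas 4.1 and 4.3, its dimension is $((q+1)r+o(1))\dim W$.

If $\Pi_bW=W$, then $(1+b)|_W:W\to\Omega$ is $N$-equivariant for some extension to $N$ of the $I$-action on $W$. There are at most $|\operatorname{End}_I(W)|$ such extensions. For each, the same lemmas give $\dim\operatorname{Hom}_N(W,\Omega)=(\frac{q+1}2r+o(1))\dim W$. Dividing the two counts proves the lemma. ∎

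Put $\mathcal P=\Omega^\vee$. Given integers $\ell,m\ge1$ and a subspace $X_0\subset\Omega[\mathfrak m^m]$, the associated *cell* is the set of $K$-subrepresentations $\rho\subset\Omega$ satisfying
$$\rho[\mathfrak m^m]=X_0,\qquad\rho^\perp\cap\mathfrak m^m\mathcal P\subset\mathfrak m^\ell\rho^\perp.\tag{7}$$
There are only countably many cells.

**Lemma 6.3.** *Let $\pi\subset\Omega$ be a $K$-subrepresentation with torsion dual, and let $\eta>0$. Then $\pi$ belongs to a cell $\mathcal C$ with the following properties.*

*(a) If $W$ is an $I$-stable subspace of some $\rho\in\mathcal C$, of sufficiently large finite dimension, then $\dim\operatorname{End}_I(W)\le\eta\dim W$.*

*(b) There is $v_0$ such that, for every $v\geq v_0$ and every finite-dimensional $K$-stable $E\supset\Omega[\mathfrak m^m]$,*
$$\#\{\rho\cap E:\ \rho\in\mathcal C,\ \dim(\rho\cap E)=v\}\le|k|^{(r+\eta)v}.$$

*Proof.* Put $Q=\Omega/\pi$, so that $r_K(Q)=r$. By Lemma 4.3, choose $c$ such that
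$$\dim\operatorname{Hom}_K(X,Q)\le(r+\eta/4)\dim X+c\,g(X).\tag{8}$$
Choose $\ell\ge4c/\eta$ and $j\ge2D/\eta$. Take $\theta:\pi^j\to C^\infty(H,k)^D$ from Lemma 4.2, with finite kernel $\kappa$. By Artin–Rees, we can choose $m$ such that $\pi$ satisfies the second condition in (7) and $\mathfrak m^{m-1}\kappa=0$. Let $\mathcal C$ be the cell given by $\ell$, $m$ and $\pi[\mathfrak m^m]$.

(a) Extend $\theta$ to $\Omega^j$, using injectivity of its target. For $\rho\in\mathcal C$, let $\kappa_\rho$ be its kernel on $\rho^j$. Then $\kappa_\rho[\mathfrak m^m]=\kappa=\kappa_\rho[\mathfrak m^{m-1}]$, which forces $\kappa_\rho=\kappa$. So (2) holds for every $\rho\in\mathcal C$ with the same constants. Now use $\operatorname{End}_I(W)\subset\operatorname{Hom}_H(W,\rho)$ and Lemma 4.1.

(b) For $\rho\in\mathcal C$, put $L=\rho^\perp$ and $V=\rho\cap E$. By (7), the $K$-module
$$\bar L=(L+\mathfrak m^m\mathcal P)/(\mathfrak m^\ell L+\mathfrak m^m\mathcal P)$$
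is independent of $\rho$, and the natural map $L/\mathfrak m^\ell L\to\bar L$ is an isomorphism. Taking $\rho=\pi$ shows that $\bar L$ is a quotient of $Q^\vee$.

For $i\ge m$, put
$$L_i=L+E^\perp+\mathfrak m^i\mathcal P=V[\mathfrak m^i]^\perp,\qquad X_i=V[\mathfrak m^{i+\ell}]/V[\mathfrak m^i].$$
We count the possibilities for $L_{i+\ell}$, given $L_i$. The submodule
$$B_i=\mathfrak m^\ell L_i+E^\perp=\mathfrak m^\ell L+E^\perp+\mathfrak m^{i+\ell}\mathcal P$$
is determined by $L_i$. Since $E^\perp\subset\mathfrak m^m\mathcal P$, there is a natural surjection $L_i/B_i\to\bar L$, also determined by $L_i$.

The submodule $L_{i+\ell}/B_i$ is a quotient of $L/\mathfrak m^\ell L$, so it maps isomorphically onto $\bar L$. It is therefore the image of a section of this surjection. The kernel of the surjection is isomorphic to $L_i/L_{i+\ell}=X_i^\vee$. Consequently $L_i$ determines $X_i$ up to isomorphism, and the number of possibilities for $L_{i+\ell}$ is at most
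$$|\operatorname{Hom}_K(\bar L,X_i^\vee)|\le|\operatorname{Hom}_K(X_i,Q)|.\tag{9}$$

Suppose $\dim V=v$, and put $Y=\operatorname{gr}V^\vee$. By averaging, there is $i_0\in[m,m+\ell)$ such that $\sum_i\dim Y_{i+\ell-1}\le v/\ell$, where $i$ runs over $i_0,i_0+\ell,\dots$. The symbol of an $H$-invariant vector in
$$X_i^\vee=\mathfrak m^iV^\vee/\mathfrak m^{i+\ell}V^\vee$$
either has degree $i+\ell-1$ or lies in $\operatorname{soc}Y$. Hence $\sum_i g(X_i)\le v/\ell+\sigma(V)$. By (8) and Lemma 4.1, for large $v$,
$$\sum_i\dim\operatorname{Hom}_K(X_i,Q)\le(r+3\eta/4)v.\tag{10}$$

Fix $i_0$ and $L_{i_0}$. Build a chain $L_{i_0},L_{i_0+\ell},\dots$ by choosing each term uniformly among the possibilities. By (9) and (10), for each $V$ of dimension $v$ with these initial data, the chain ends at $V^\perp$ with probability at least $|k|^{-(r+3\eta/4)v}$. So there are at most $|k|^{(r+3\eta/4)v}$ such $V$. The number of pairs $(i_0,L_{i_0})$ is bounded independently of $E$ and $v$, which proves (b). ∎

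*Proof of Theorem 6.1.* Fix a rational $\varepsilon>0$ and an integer $s\in[0,e]$. Put $\eta=r\varepsilon/4$, and fix a cell $\mathcal C$ satisfying (a) and (b) for this $\eta$.

Let $\mathcal E_n$ be the event that, for some $\rho\in\mathcal C$, the spaces $V=\rho\cap E_{n,s}$ and $W=V\cap E'_{n,s}$ satisfy
$$\dim V\ge n,\qquad\tfrac{q+1}2\dim W\ge(1+\varepsilon)\dim V,\qquad\Pi_bW=W.$$
The spaces $E_{n,s}$ and $E'_{n,s}$ do not depend on $b$, and $V$ determines $W$. For large $n$, Lemmas 6.2 and 6.3 give
$$\Pr(\mathcal E_n)\le\sum_{v\ge n}|k|^{(r+\eta)v}\,|k|^{2\eta v-r(1+\varepsilon)v}=\sum_{v\ge n}|k|^{-\eta v}.$$
This is summable in $n$. By the Borel–Cantelli lemma, almost surely only finitely many $\mathcal E_n$ occur. This holds simultaneously for the countably many triples $(\varepsilon,s,\mathcal C)$.

Now suppose $\Omega_b$ contains a supersingular $\pi$ with $\delta(\pi)\le d$. Then $\pi^\vee$ is torsion. Also $\dim\pi[\mathfrak m^n]\ge n$, because $\pi$ is infinite-dimensional. Proposition 5.1 supplies $\varepsilon$ and $s$, and Lemma 6.3 supplies a cell containing $\pi$, such that infinitely many $\mathcal E_n$ occur. So $b$ lies in a null set. ∎

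## 7. Proofs of Theorems A and B

**A starting representation.** Take $k=\mathbb F_q$, and let $\zeta$ be the identity character of $Z=\mathbb F_q^\times$. Let $\Omega$ be the smooth induction $\operatorname{Ind}_Z^K\zeta$. It is a direct summand of $C^\infty(K,k)$, so it is admissible and injective.

Write $\Omega^{I_1}=\bigoplus_\chi J_\chi$, where $\chi$ runs over the characters of $I$ extending $\zeta$. Each eigenspace $J_\chi$ has dimension $q+1$. Since $\zeta(-1)=-1$, each $\chi$ differs from its conjugate $\chi'$ under $\Pi$.

The operator $\mathsf T=\sum_u uw$ maps $J_\chi$ to $J_{\chi'}$. It is nonzero, as one sees by applying it to a function supported on $I$. Since $\chi\ne\chi'$, the quadratic relation in the finite Hecke algebra gives $\mathsf T^2=0$. So for each pair $\{\chi,\chi'\}$, the maps $J_\chi\rightleftarrows J_{\chi'}$ form a two-periodic complex, with ranks $\alpha,\beta\ge1$ and $\alpha+\beta\le q+1$.

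Such a complex is determined up to isomorphism by its dimensions and ranks. We may therefore identify both spaces with
$$k[x,y]/(xy,\ x^\alpha-y^\beta)\ \oplus\ \bigl(k[x,y]/(x,y)\bigr)^{q+1-\alpha-\beta}$$
so that the two maps become multiplication by $x$ and by $y$. Let $\Pi$ interchange $J_\chi$ and $J_{\chi'}$ through these identifications. Then $\mathsf U=\mathsf T\Pi$ is nilpotent on $\Omega^{I_1}$.

As in [Pa1, Le], write $\Omega|_I=\bigoplus_\chi\Omega^\chi$, where $\Omega^\chi$ is an injective envelope of $J_\chi$. For each pair, extend $\Pi$ to an isomorphism from $\Omega^\chi$ to the $\Pi$-twist of $\Omega^{\chi'}$, and use its inverse on $\Omega^{\chi'}$. This makes $\Omega$ a $G$-representation.

Choose $b$ as in Theorem 6.1. The operator $\mathsf U$ is still nilpotent on $\Omega_b^{I_1}$. The group $\mathrm{SL}_2(F)$ acts trivially on every finite-dimensional smooth representation, whereas $-1\in\mathrm{SL}_2(F)$ acts on $\Omega_b$ by $-1$. Hence:

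$(*)$ *Every irreducible subrepresentation of $\Omega_b$ is supersingular and has $\delta>d$.*

**Proof of Theorem A.** Since $\Omega_b^\vee$ is noetherian, $\Omega_b$ has an irreducible subrepresentation $\pi$. The division ring $k'=\operatorname{End}_G(\pi)$ embeds in $\operatorname{End}_k(\pi^{I_1})$, so it is a finite field. Viewed over $k'$, the representation $\pi$ is absolutely irreducible, and $\delta(\pi)>d$ by $(*)$.

For general $n$, extend scalars from $k'$ to $\overline{\mathbb F}_p$. Parabolically induce the tensor product of $\lfloor n/2\rfloor$ copies of $\pi$, together with one character if $n$ is odd. By [He, Theorem 1.1], an induction from supersingular blocks, at most one of which has size one, is irreducible and admissible.

The partial flag variety has dimension $\binom n2-\lfloor n/2\rfloor$ over $F$. Counting invariants under congruence subgroups by the Iwasawa decomposition shows that the induced representation has Gelfand–Kirillov dimension
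$$d\Bigl(\tbinom n2-\lfloor n/2\rfloor\Bigr)+\lfloor n/2\rfloor\,\delta(\pi)\ \ge\ d\tbinom n2+\lfloor n/2\rfloor.\qquad∎$$

**Proof of Theorem B.** We lift as in [Pa2]. The module $\Omega_b^\vee$ is finitely generated and projective over $k[[K]]$. Since $p$ is odd, it is also projective over $k[[N]]$. Lift it to projective modules over $W(k)[[K]]$ and $W(k)[[N]]$, where $W(k)$ is the ring of Witt vectors.

The restrictions of these lifts to $I$ are projective and have the same reduction. They are therefore isomorphic by a map lifting the identity, and the two actions glue to an action of $G=K*_IN$. By duality [ST], we obtain an admissible unitary Banach representation whose unit ball reduces to $\Omega_b$.

Its dual is noetherian, so it has an irreducible closed subrepresentation. By [DS, Theorem 1.1], after a finite extension of coefficients this is a direct sum of absolutely irreducible admissible representations. Let $\mathbf B$ be one of them.

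The reduction of the induced unit ball of $\mathbf B$ is a nonzero subrepresentation of $\Omega_b\otimes_kk''$, for a finite extension $k''/k$. Over $k$, the latter is a finite direct sum of copies of $\Omega_b$. So the reduction contains a copy of an irreducible subrepresentation of $\Omega_b$. By $(*)$, the Gelfand–Kirillov dimension of $\mathbf B$ exceeds $d$. By Sorgdrager's theorem, its locally analytic vectors have no infinitesimal character. ∎

## References

- [Ar] K. Ardakov, *Prime ideals in nilpotent Iwasawa algebras*, Invent. Math. 190 (2012).
- [AB] K. Ardakov, K. A. Brown, *Ring-theoretic properties of Iwasawa algebras: a survey*, Doc. Math., Extra Vol. Coates (2006).
- [AW] K. Ardakov, S. Wadsley, *Γ-invariant ideals in Iwasawa algebras*, J. Pure Appl. Algebra 213 (2009).
- [AWZ] K. Ardakov, F. Wei, J. J. Zhang, *Reflexive ideals in Iwasawa algebras*, Adv. Math. 218 (2008).
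- [AVV] M. J. Asensio, M. Van den Bergh, F. Van Oystaeyen, *A new algebraic approach to microlocalization of filtered rings*, Trans. AMS 316 (1989).
- [BL] L. Barthel, R. Livné, *Irreducible modular representations of GL₂ of a local field*, Duke Math. J. 75 (1994).
- [BeL] J. Bernstein, V. Lunts, *On non-holonomic irreducible D-modules*, Invent. Math. 94 (1988).
- [Bj] J.-E. Björk, *The Auslander condition on Noetherian rings*, Lecture Notes in Math. 1404 (1989).
- [BHHMS] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Gelfand–Kirillov dimension and mod p cohomology for GL₂*, Invent. Math. 234 (2023).
- [BP] C. Breuil, V. Paškūnas, *Towards a modulo p Langlands correspondence for GL₂*, Mem. AMS 216 (2012).
- [DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge, 1999.
- [Do] G. Dospinescu, *Actions infinitésimales dans la correspondance de Langlands locale p-adique*, arXiv:1102.4788.
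- [DS] G. Dospinescu, B. Schraen, *Endomorphism algebras of admissible p-adic representations of p-adic Lie groups*, arXiv:1106.2446.
- [DL] A. Dotto, B. V. Le Hung, *Gelfand–Kirillov dimension and mod p cohomology for inner forms of GL₂*, arXiv:2604.15164.
- [EP] M. Emerton, V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).
- [Fu] W. Fu, *Simple Iwasawa modules with large canonical dimension of quaternion algebra over ℚₚ*, arXiv:2504.14490.
- [He] F. Herzig, *The classification of irreducible admissible mod p representations of a p-adic GLₙ*, Invent. Math. 186 (2011).
- [Le] D. Le, *Irreducible smooth representations in defining characteristic without central character*, arXiv preprint, 2024.
- [LvO] H. Li, F. Van Oystaeyen, *Zariskian filtrations*, Kluwer, 1996.
- [Pa1] V. Paškūnas, *Coefficient systems and supersingular representations of GL₂(F)*, Mém. SMF 99 (2004).
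- [Pa2] V. Paškūnas, *Admissible unitary completions of locally ℚₚ-rational representations of GL₂(F)*, Represent. Theory 14 (2010).
- [Pas] D. Passman, *Infinite crossed products*, Academic Press, 1989.
- [ST] P. Schneider, J. Teitelbaum, *Banach space representations and Iwasawa theory*, Israel J. Math. 127 (2002).
- [Sch] B. Schraen, *Sur la présentation des représentations supersingulières de GL₂(F)*, J. reine angew. Math. 704 (2015).
- [So] R. Sorgdrager, *Gelfand–Kirillov bound for p-adic Banach representations with infinitesimal character for GL₂ and quaternion units*, arXiv:2602.08856.
- [St] J. T. Stafford, *Module structure of Weyl algebras*, J. London Math. Soc. 18 (1978).
- [Zh] J. Zhao, with an appendix by Y. Hu, *Ramified tori and Gelfand–Kirillov dimension of mod p representations*, arXiv:2611.04350.
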